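\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\SU{\mathcal{SU}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title[Coherent systems and the birational type of $\cU_C(r,d)$]{Coherent systems and the birational classification of the moduli spaces $\cU_C(r,d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

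\begin{abstract}
Let $C$ be a smooth projective complex curve of genus $g>1$. Bolognesi and Brivio fibered the moduli space of coherent systems of type $(r,rg,r)$, which is birational to $\cU_C(r,0)$, in GIT quotients $(\PP^{r-1})^{rg}/\!/PGL(r)$. We show that this fibration is birationally trivial only for $r=g=2$, and that its generic fiber has torsion order $r$ when $g\ge3$. For very general $C$ we prove two intrinsic statements. If a prime $p\le g/3-1$ divides $r$ and $d$, then $\cU_C(r,d)$ is not stably birational to the product of the Jacobian with any variety. If $g\ge 3r+2$, then $\cU_C(r,d)$ and $\cU_C(r,d')$ are birational if and only if $\gcd(r,d)=\gcd(r,d')$. This is the converse of a theorem of King and Schofield.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\ge2$, with Jacobian $J$. We write $\cU_C(r,d)$ for the moduli space of semi-stable bundles of rank $r$ and degree $d$, and $\SU_C(r,L)$ for the fiber of the determinant map over $L$. Put $h=\gcd(r,d)$. King and Schofield \cite[Thm.~1.1]{KS} proved that $\cU_C(r,d)$ is birational to $\cU_C(h,0)\times\PP^{(r^2-h^2)(g-1)}$. For $h=1$ it is therefore birational to the product of $J$ and a projective space. Their theorem does not say whether different values of $h$ give different birational types, nor whether a product decomposition exists when $h>1$.

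Bolognesi and Brivio \cite{BB} studied $\cU_C(r,0)$ by means of coherent systems. For $\alpha>g(r-1)$ the moduli space $G_\alpha(r,rg,r)$ is birational to $\cU_C(r,0)$, and the degeneracy divisor of the evaluation map defines the \emph{fundamental map}
$$\Phi\colon G_\alpha(r,rg,r)\longrightarrow C^{(rg)}.$$
Their main theorem identifies the general fiber of $\Phi$, suitably compactified, with the rational variety $(\PP^{r-1})^{rg}/\!/PGL(r)$. Fixing the determinant gives a similar fibration of $\SU_C(r,L)$ over $|L|=\PP^{(r-1)g}$. The birational type of the total space, however, depends on the \emph{generic} fiber, which is a twisted form of this quotient. Our aim is to measure the twist, and to show that it cannot be removed by a change of birational model.

The \emph{torsion order} $\tau(X)$ of a geometrically integral variety $X$ over a field of characteristic zero is the least positive integer that kills the group $A_0(\overline X_F)$ of classes of $0$-cycles of degree zero for all field extensions $F$. Here $\overline X$ is a smooth projective model. It is a stable birational invariant, and it equals $1$ if $X$ is retract rational; see \cite{CL} and \cite[Lemme 1.5]{CTP}. Our first theorem holds for every curve and every rank.

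\begin{theorem}\label{A}
Let $r\ge2$. Let $X$ be the generic fiber of $\Phi$, or of its restriction over $|L|$ for a general $L\in\pic^{rg}(C)$.
\begin{enumerate}
\item If $g\ge3$, then $\tau(X)=r$.
\item If $r=g=2$, then $X$ is rational. In all other cases it is not retract rational.
\end{enumerate}
\end{theorem}

This leaves open the possibility that some other birational map splits the moduli space. Our two main theorems exclude it. Say that $C$ is \emph{$p$-degenerate} if $J$ has totally toric reduction for some identification of $\CC$ with an algebraic closure of $\Frac W(\overline\FF_p)$. A very general curve is $p$-degenerate for every prime $p$ (see Section \ref{secU}).

\begin{theorem}\label{B}
Let $p$ be a prime dividing $r$ and $d$, and let $C$ be $p$-degenerate of genus $g\ge3p+3$. Then $\cU_C(r,d)$ is not stably birational to $J\times Z$ for any variety $Z$. In particular, $G_\alpha(r,rg,r)$ is not stably birational to $C^{(rg)}\times Z$ for any $Z$.
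\end{theorem}

For example, on a very general curve of genus at least $9$ and in every even rank, $\cU_C(r,0)$ is not stably birational to its \'etale cover $J\times\SU_C(r,\cO_C)$.

\begin{theorem}\label{C}
Let $X$ be the generic fiber of $\det\colon\cU_C(r,d)\to\pic^d(C)$. Then $\tau(X)$ divides $h$. If $q$ is a power of a prime $p$ which divides $h$, and $C$ is $p$-degenerate of genus $g\ge3q+2$, then $q$ divides $\tau(X)$.
\end{theorem}

This gives the following classification.

\begin{corollary}\label{D}
Let $C$ be very general and let $C'$ be any curve of genus at least $2$. Put $h=\gcd(r,d)$ and $h'=\gcd(r',d')$, and assume $g\ge3q+2$ for every prime power $q$ dividing $h$ or $h'$. Then $\cU_C(r,d)$ and $\cU_{C'}(r',d')$ are stably birational if and only if $C\cong C'$ and $h=h'$. They are birational if and only if, in addition, $r=r'$.
\end{corollary}

Some hypothesis on the genus is necessary, since $\cU_C(2,0)$ is birational to $J\times\PP^3$ when $g=2$. We do not know whether our bounds, or the degeneracy hypothesis, can be removed in the other cases. We make no claim about the rationality of $\SU_C(r,L)$ over $\CC$.

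The proofs follow the Brauer class that obstructs a universal bundle, whose importance for these questions is known from \cite{KS,Hof}. The idea of constraining a Brauer class on a line by three splitting fields is due to Florence and Reichstein \cite{FR}. They used it to construct forms of $\overline M_{0,n}$ that are not retract rational, and theirs is the closest earlier result to Theorem \ref{A}; it concerns $r=2$. Positive results on forms of $(\PP^{r-1})^n/\!/PGL(r)$ are in \cite{Iy}. The case of Theorem \ref{A} with $g=2$ and $r$ prime reduces to a statement on lattices which is essentially known from the theory of multinorm tori \cite{En,HKO}.

For Theorems \ref{B} and \ref{C} only the determinant is fixed, and the splitting fields are free to move. The key step, Proposition \ref{key}, says that over a suitable $p$-adic field a few norms are enough to recover them. It rests on the filtration of Bloch and Kato \cite{BK}, which was applied to algebraic cycles in \cite{BE}. Differential forms in characteristic $p$ were used as obstructions to rationality in \cite{Ko,To}.

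\medskip
\textbf{Description of contents.}
Section \ref{secY} introduces the Brauer class and relates it to the torsion order. Section \ref{secK} proves the key step. In Section \ref{secR} we show that the reduction modulo $p$ of certain Brauer classes is constant along a disc. Theorem \ref{A} is proved in Section \ref{secPhi}, and the results on $\cU_C(r,d)$ in Section \ref{secU}.

\section{The fundamental map and its Brauer class}\label{secY}

Let $d>r\ge2$. We fix a point $c_0\in C$ and use it to identify $\pic^d(C)$ with $J$. Let $S\subset(C\times\PP^{r-1})^{(d)}$ be the open set of cycles whose image in $C$ is a reduced divisor. The group $PGL(r)$ acts generically freely on $S$. Hence a dense invariant open subset of $S$ is a $PGL(r)$-torsor over a smooth variety $Y=Y_{r,d}$, which we may shrink when needed. Projection to $C$ gives maps
$$\Phi\colon Y\to C^{(d)},\qquad \det\colon Y\to J,$$
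and the torsor defines a class $\beta\in\Br(Y)$. We write $Y_D$ and $Y_t$ for the fibers over $D\in C^{(d)}$ and $t\in J$.

\begin{lemma}\label{models}
For $\alpha>g(r-1)$, the variety $Y_{r,rg}$ is birational to $G_\alpha(r,rg,r)$ over $C^{(rg)}$. For $d\gg0$, the variety $Y_{r,d}$ is stably birational to $\cU_C(r,d)$ over $J$.
\end{lemma}

\begin{proof}
As in \cite[\S6]{BB}, we dualize the evaluation map. A generically generated system $(E,V)$ of type $(r,d,r)$, together with a basis of $V$, is then a torsion quotient of $\cO_C^r$ of length $d$. These quotients form a smooth irreducible Quot scheme which contains $S$ as an open subset. The space $G_\alpha(r,rg,r)$ is non-empty and consists of generically generated systems \cite[Thms.~4.4 and 5.6]{BGMN}. Since $\alpha$-stability is open, the first claim follows.

For $d\gg0$ every stable bundle $E$ is globally generated and has $H^1(E(-c_0))=0$. So $Y_{r,d}$ is birational to the space of pairs $(E,V)$ with $E$ stable and $V\to E_{c_0}$ bijective. This space is a torsor under the vector bundle with fibers $\operatorname{Hom}(E_{c_0},H^0(E(-c_0)))$. Scalars act trivially on that bundle, so it descends to the stable locus of $\cU_C(r,d)$.
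\end{proof}

In the next two lemmas $k\subset\CC$ is a finitely generated field over which all the data are defined, and $F$ is any extension of $k$.

\begin{lemma}\label{points}
Let $D\in C^{(d)}(F)$ with $Y_D\ne\emptyset$. The classes $\beta(P)$ for $P\in Y_D(F)$ are exactly the elements of $\Br(F)$ which have index dividing $r$ and vanish in all residue fields of $D$. In particular their index divides $h$.
\end{lemma}

\begin{proof}
Let $Q$ be a Severi--Brauer variety of dimension $r-1$ over $F$. The points of $Y_D(F)$ with class $[Q]$ are the images of the $F$-points of the corresponding twist of the torsor. This twist is a dense open subset of the Weil restriction $R_{D/F}(Q_D)$. If it has an $F$-point, then $Q_D$ is split. If $Q_D$ is split, the Weil restriction is rational and its $F$-points are dense. Finally, the degrees of the residue fields of $D$ add up to $d$.
\end{proof}

Let $B$ be $C^{(d)}$, or a general complete linear system $|L|\subset C^{(d)}$, or $J$, and assume $d\ge2g$. Let $X$ be the generic fiber of $Y$ over $B$.

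\begin{lemma}\label{torsion}
The torsion order $n=\tau(X)$ divides $h$. After enlarging $k$, there is a dense open set $B^0\subset B$ with the following property. For any $F$, any $t\in B^0(F)$ and any $P_0,P_1\in Y_t(F)$, there are finite extensions $E_j$ of $F(s)$, points $Q_j\in Y_t(E_j)$ and integers $n_j$ such that
$$\gamma=\sum_j n_j\cores_{E_j/F(s)}\beta(Q_j)\in\Br(F(s))$$
is unramified at $0$ and $\infty$, and $\gamma(0)-\gamma(\infty)=n(\beta(P_1)-\beta(P_0))$.
\end{lemma}

\begin{proof}
The total space $T$ of the torsor over $X$ is rational over $\CC(B)$. Indeed, it is open in a Weil restriction of $\PP^{r-1}$ or, if $B=J$, in a family of these over a projective space. Fix a rational point $O\in X$ which lifts to $T$. Over any extension of $\CC(B)$, the group $A_0$ is generated by norms of cycles $P-O$, with $P$ a point of $X$ over a finite extension. By Lemma \ref{points}, $P$ lifts to $T$ over a further extension of degree dividing $h$. There $P-O$ is rationally equivalent to zero. Hence $n$ divides $h$.

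The vanishing of $n(\eta-O)$, where $\eta$ is the generic point of $X$, gives a decomposition of $n$ times the diagonal of $\overline X$. Spread out $\overline X$ and this decomposition over an open set $B^0$. Then for $t\in B^0(F)$, the cycle $n(P_1-P_0)$ is rationally equivalent to zero on a smooth projective compactification $\overline Y_t$.

By the moving lemma for rational equivalences (\cite[\S2.3]{Fu}; see also \cite{Bl}), this cycle equals $\Gamma(0)-\Gamma(\infty)$ for a $1$-cycle $\Gamma=\sum n_j\Gamma_j$ on $\overline Y_t\times\PP^1$ such that each $\Gamma_j$ dominates $\PP^1$ and has its fibers over $0$ and $\infty$ in $Y_t$. Let $Q_j$ be given by the generic point of $\Gamma_j$. The claim follows because corestriction along a finite flat map commutes with base change.
\end{proof}

\section{Norms and Brauer classes in mixed characteristic}\label{secK}

Fix a prime $p$ and a power $q>1$ of $p$. We identify $\CC$ with an algebraic closure of $\Frac W(\overline\FF_p)$ and fix compatible roots of unity. From now on $k\subset\CC$ is a finite extension of $\Frac W(\overline\FF_p)$ containing $\mu_q$, which we enlarge when needed. Let $\pi$ be a uniformizer of $k$, and put $e=v_\pi(p)$ and $e'=ep/(p-1)$.

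We call a henselian discretely valued extension $K$ of $k$ \emph{admissible} if $\pi$ is a uniformizer of $K$. Its residue field is denoted by $\widetilde K$. We often use the same letter for a unit and its residue. Milnor $K$-groups are denoted by $K_j^M$, and $\Nm$ is the norm. For $\gamma\in\Br(E)$ and $u\in E^*$, the product $\gamma\cup(u)$ is taken in $H^3(E,\QQ/\ZZ(2))$. We use the following results.

\smallskip
\noindent\textbf{(F1)} If $E$ has characteristic $p$, then $K^M_j(E)$ has no $p$-torsion (Izhboldin), and $\dlog\colon K^M_j(E)/p\to\Omega^j_E$ is injective (Bloch--Gabber--Kato). See \cite[Ch.~9]{GS}.

\smallskip
\noindent\textbf{(F2)} Let $E$ have characteristic $0$. If $\mu_M\subset E$, then $\{f,g\}\mapsto(f,g)_M$ is an isomorphism $K^M_2(E)/M\to\Br(E)[M]$. The map $H^3(E,\mu_p^{\otimes2})\to H^3(E,\QQ/\ZZ(2))$ is injective. Both statements follow from the Merkurjev--Suslin theorem \cite[Ch.~8]{GS}.

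\smallskip
\noindent\textbf{(F3)} Let $K$ be admissible with $\widetilde K$ separably closed. Then $K^M_j(K)/p\cong H^j(K,\mu_p^{\otimes j})$. Let $U^0=K^M_j(K)/p$, and for $m\ge1$ let $U^m$ be generated by the symbols whose first entry is congruent to $1$ modulo $\pi^m$. Then $U^m\cdot U^{m'}\subset U^{m+m'}$, and $U^m=0$ for $m\ge e'$. Specialization and the tame symbol give
$$U^0/U^1\cong K^M_j(\widetilde K)/p\oplus K^M_{j-1}(\widetilde K)/p.$$
For $0<m<e'$ there is a surjection $\rho_m\colon\Omega^{j-1}_{\widetilde K}\oplus\Omega^{j-2}_{\widetilde K}\to U^m/U^{m+1}$, given by
\begin{align*}
(c\dlog w_1\wedge\dots\wedge\dlog w_{j-1},\,0)&\mapsto\{1+\pi^mc,w_1,\dots,w_{j-1}\},\\
(0,\,c\dlog w_1\wedge\dots\wedge\dlog w_{j-2})&\mapsto\{1+\pi^mc,w_1,\dots,w_{j-2},\pi\}.
\end{align*}
If $p\nmid m$, it is bijective on the first summand. If $p\mid m$, its kernel consists of the pairs of closed forms. See \cite[Cor.~1.4.1 and \S\S4--5]{BK} or \cite{Na}.

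\smallskip
We first compute the norm on these graded pieces. Let $K$ be as in (F3), let $a$ be a unit, and suppose that $\{a\}\cup\mathcal B$ is a finite $p$-basis of $\widetilde K$. Put $z=a^{1/q}$. Then $K(z)$ is admissible, and its residue field $\widetilde K(z)$ has $p$-basis $\{z\}\cup\mathcal B$. Every differential form over $\widetilde K(z)$ can be written uniquely as
$$\omega=\sum_{i=0}^{q-1}z^i(\mu_i+\dlog z\wedge\nu_i),$$
where $\mu_i,\nu_i$ lie in the exterior $\widetilde K$-algebra on $d\mathcal B$. Its trace is $\Tr\omega=\dlog a\wedge\nu_0$. The trace commutes with $d$ and with right multiplication by forms over $\widetilde K$. The formula also shows that
\begin{equation}\label{nondeg}
\omega=0\iff\Tr(z^i\omega)=0\ \text{ and }\ \Tr(z^i\omega\wedge dz)=0\quad\text{for }0\le i<q.
\end{equation}

\begin{lemma}\label{norm}
The norm from $K(z)$ to $K$ preserves the filtration $U^m$. On $U^0/U^1$ it corresponds to $\Tr$ under $\dlog$, in each component. For $0<m<e'$ we have $\Nm\rho_m(\eta,\eta')=\rho_m(\Tr\eta,\Tr\eta')$.
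\end{lemma}

\begin{proof}
Norms and traces are transitive along the tower of the fields $K(z^{p^i})$, so we may assume $q=p$.

Let $m>0$, and lift $\mathcal B$ to $K$. The group $U^m/U^{m+1}$ of $K(z)$ is generated by symbols $\{w,w_2,\dots,w_j\}$, where $w=1+\pi^mcz^i$ with $c\in\cO_K^*$ and $0\le i<p$, and the other entries are distinct elements of $\{z,\pi\}\cup\mathcal B$. Note that $\Nm w\equiv1$ modulo $\pi^{m+1}$. There are three cases.
\begin{itemize}
\item If $z$ is not an entry, the norm lies in $U^{m+1}$ by the projection formula.
\item If $z$ is an entry and $i\ne0$, the same is true, because $i\{w,z\}=-\{w,-\pi^mc\}$.
\item If $z$ is an entry and $i=0$, the norm replaces $z$ by $\pm a$.
\end{itemize}
These agree with the formula for $\Tr$. Descending induction on $m$ proves the claims for $m>0$.

The norm commutes with specialization and with the tame symbol \cite[\S7.4]{GS}. So for $m=0$ we must check that $\dlog\circ\Nm=\Tr\circ\dlog$ on $K^M_j(\widetilde K(z))$. Polynomials of degree less than $p$ split over $\widetilde K$. By the Bass--Tate lemma \cite[\S7.2]{GS}, the group is therefore generated by symbols with all entries but one in $\widetilde K^*$. We may take the remaining entry to be $c$, $z$ or $1-cz$, with $c\in\widetilde K^*$. The first two cases are clear, and
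$$\Tr\dlog(1-cz)=\frac{-c^pa}{1-c^pa}\dlog a=\dlog(1-c^pa).\qedhere$$
\end{proof}

We now fix the field used in the rest of the paper. Let $N=3q+2$. Give $k(a,b,x_1,\dots,x_N)$ the Gauss valuation, and let $F$ be the completion of its strict henselization. Put
$$a_1=a,\quad a_2=b,\quad a_3=a+b-ab,\qquad z_i=a_i^{1/q},\qquad F_i=F(z_i),$$
and
$$\beta_0=(a,b)_q\in\Br(F),\qquad u_l=\prod_{i=1}^3(x_l^q-a_i)=\prod_{i=1}^3\Nm_{F_i/F}(x_l-z_i).$$
The class $\beta_0$ is split by each $F_i$. For $i=3$, put $a'=a(1-b)$. Then $a_3=a'+b$, and $\{a,b\}=\{a',b\}=\{a_3,-b/a'\}$.

\begin{proposition}\label{key}
Let $K\supset F$ be an admissible field. Assume that $\widetilde K$ is separably closed and has a finite $p$-basis containing $a,b,x_1,\dots,x_N$. Let $\gamma\in\Br(K)$ be a $p$-primary class with $\gamma\cup(u_l)=0$ for $l=1,\dots,N$. Then $\gamma$ is split by each of the fields $K(z_1)$, $K(z_2)$, $K(z_3)$.
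\end{proposition}

\begin{proof}
Suppose not. After multiplying $\gamma$ by a power of $p$, its restrictions $\gamma_i$ to the fields $K(z_i)$ are killed by $p$ and are not all zero. We view $\gamma_i$ in $K^M_2(K(z_i))/p$. The projection formula, (F2) and (F3) give
\begin{equation}\label{rel}
\sum_{i=1}^3\Nm\bigl(\gamma_i\cdot\{x_l-z_i\}\bigr)=0\quad\text{in }K^M_3(K)/p,\qquad l=1,\dots,N.
\end{equation}

Let $m$ be the largest integer such that all $\gamma_i$ lie in $U^m$. We attach forms to the class of $\gamma_i$ in $U^m/U^{m+1}$ as follows.
\begin{itemize}
\item If $m=0$, take $\dlog$ of its two components.
\item If $p\nmid m$, write it as $\rho_m(\eta,0)$ and take $\eta$.
\item If $m>0$ and $p\mid m$, write it as $\rho_m(\eta,\eta')$ and take $d\eta$ and $d\eta'$.
\end{itemize}
By (F1) and (F3), these forms determine the class. Choosing one component, we get forms $\omega_i$ over $\widetilde K(z_i)$, of the same degree $j\le2$ and not all zero. By Lemma \ref{norm}, the relations \eqref{rel} imply
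\begin{equation}\label{rel2}
\sum_{i=1}^3\Tr\Bigl(\omega_i\wedge\frac{dx_l-dz_i}{x_l-z_i}\Bigr)=0,\qquad l=1,\dots,N.
\end{equation}

Consider the following rational functions of a variable $T$, whose values are forms over $\widetilde K$ of degrees $j$ and $j+1$:
\begin{align*}
A(T)&=\sum_{i=1}^3\frac{\sum_{n=0}^{q-1}T^{q-1-n}\Tr(z_i^n\omega_i)}{T^q-a_i},\\
A'(T)&=\sum_{i=1}^3\frac{\sum_{n=0}^{q-1}T^{q-1-n}\Tr(z_i^n\omega_i\wedge dz_i)}{T^q-a_i}.
\end{align*}
Then \eqref{rel2} reads $A'(x_l)=A(x_l)\wedge dx_l$.

Expand $A$ and $A'$ in the exterior monomials given by the $p$-basis of $\widetilde K$. Each coefficient is a fraction whose numerator has degree less than $3q$. All traces lie in the ideal generated by $da$ and $db$, so a monomial that occurs involves at most two of the $dx_l$. Its coefficient in $A'$ vanishes at every $x_l$ such that $dx_l$ is not involved. This gives at least $N-2=3q$ zeros, and so $A'=0$. Hence $A(x_l)\wedge dx_l=0$ for all $l$, and the same count gives $A=0$.

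The three denominators $T^q-a_i$ are pairwise coprime. Therefore all the traces appearing in $A$ and $A'$ vanish. By \eqref{nondeg} all $\omega_i$ are zero, a contradiction.
\end{proof}

\section{Brauer classes on a disc}\label{secR}

Let $K$ be admissible. Enlarging $k$ to $k'$ replaces $K$ by $K\otimes_kk'$, which is admissible over $k'$ and has the same residue field. For $f\in K^*$, let $\bar f$ be the residue of $f\pi^{-v(f)}$. Modulo the divisible group $\overline\FF_p^*$, it does not depend on $k$ or $\pi$. By (F2), specialization in Milnor $K$-theory thus defines a homomorphism
$$\sigma\colon\Br(K)\longrightarrow K^M_2(\widetilde K)\otimes\QQ_p/\ZZ_p,\qquad (f,g)_M\mapsto\{\bar f,\bar g\}\otimes\tfrac1M.$$
Here $M$ is a power of $p$, we enlarge $k$ to contain $\mu_M$, and classes of order prime to $p$ are sent to $0$. The map $\sigma$ commutes with extensions of admissible fields. By (F1), the $p$-torsion of its target is $K_2^M(\widetilde K)/p$, which embeds in $\Omega^2_{\widetilde K}$. This has two consequences:
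\begin{itemize}
\item $\sigma$ kills every class split by an unramified extension;
\item $\sigma(\beta_0)=\{a,b\}\otimes\frac1q$ has order exactly $q$.
\end{itemize}

Let $R=F\langle s\rangle$ be the ring of power series converging on the closed unit disc. Let $\rho=|\lambda|\le1$ with $\lambda\in k^*$. We denote by $H_\rho$ the completion of $\Frac R$ for the Gauss norm of radius $\rho$, and by $K_\rho$ its maximal unramified extension. The residue field of $H_\rho$ is $\widetilde F(\bar s)$, where $\bar s$ is the residue of $s/\lambda$. In particular Proposition \ref{key} applies to $K_\rho$. We write $\sigma_\rho$ for the map $\sigma$ of $H_\rho$.

\begin{proposition}\label{rigid}
Let $\gamma\in\Br(\Frac R)$ be $p$-primary and unramified at $s=0$. Assume that, after any enlargement of $k$, it is split by $K_\rho(z_i)$ for all $\rho$ and $i$. Then $\sigma_1(\gamma)$ is the constant class $\sigma(\gamma(0))$.
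\end{proposition}

\begin{proof}
\emph{Claim 1: for each $\rho$ and $i$ there is $c_i\in\widetilde F(\bar s)^*$ with $\sigma_\rho(\gamma)=\{a_i,c_i\}\otimes\frac1q$.}

By Witt's theorem, the classes over a complete discretely valued field that are split by an unramified extension form the group $\Br(\kappa)\oplus H^1(\kappa,\QQ/\ZZ)$, where $\kappa$ is the residue field. The extension $H_\rho(z_i)/H_\rho$ has ramification index $1$ and purely inseparable residue extension. Restriction is therefore bijective on the second summand. It is surjective on the first by the Albert--Hochschild theorem \cite{Hoc}.

So there is a class $\gamma'\in\Br(H_\rho)$, split by $K_\rho$, such that $\gamma-\gamma'$ is split by the cyclic extension $H_\rho(z_i)$. Then $\gamma-\gamma'=(a_i,c)_q$ for some $c$, and $\sigma_\rho(\gamma')=0$.

\smallskip
\emph{Claim 2: $\sigma_\rho(\gamma)$ comes from $K^M_2(\widetilde F)\otimes\QQ_p/\ZZ_p$.}

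By Milnor's split exact sequence for $K^M_2(\widetilde F(\bar s))$, it suffices to show that the residue at each closed point of the affine line vanishes. Let $E$ be the residue field of such a point. By Claim 1, the residue is a multiple of $a_i\otimes\frac1q$ in $E^*\otimes\QQ_p/\ZZ_p$, for each $i$.

Suppose it is not zero. Then some multiple of it has the form $w\otimes\frac1p$ with $dw\ne0$. If $da_i\neq0$ in $\Omega^1_E$, then $a_i\otimes\frac1q$ has order $q$, so $a_i$ and $w$ generate the same subgroup of $E^*/E^{*p}$. In all cases, therefore, $\dlog a_i=h_i\dlog w$ with $h_i\in\FF_p$. Since $da_3=(1-b)\,da+(1-a)\,db$, we get
$$h_3(a+b-ab)=h_1a(1-b)+h_2b(1-a).$$
As $a$ and $b$ are algebraically independent, $h_1=h_2=h_3=h_1+h_2$. So all $h_i$ vanish, and $da=db=0$ in $\Omega^1_E$. But $E$ is a simple extension of $\widetilde F$, so the kernel of $\Omega^1_{\widetilde F}\otimes E\to\Omega^1_E$ has dimension at most $1$. This is a contradiction.

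\smallskip
It remains to compare different radii. Write $\gamma=\sum_j\pm(f_j,g_j)_M$ with $f_j,g_j\in R$. There are only finitely many radii in $(0,1]$ at which one of these series has more than one term of maximal norm. After enlarging $k$, we can choose radii $\rho_0<\dots<\rho_n=1$ in $|k^*|$ which include all of them, with $\rho_0$ smaller than all of them.

At each radius the series reduce to polynomials in $\bar s$, and $\sigma_\rho(\gamma)=\sum\pm\{\bar f_j,\bar g_j\}\otimes\frac1M$. This class is constant by Claim 2, so we may compute it by specializing at $\bar s=0$ or at $\bar s=\infty$. These specializations replace each polynomial by its lowest or its highest non-zero coefficient. Up to $\overline\FF_p^*$, the highest coefficient at $\rho_i$ is the lowest coefficient at $\rho_{i+1}$. Hence all the classes $\sigma_{\rho_i}(\gamma)$ are equal. At $\rho_0$ each series is dominated by its first non-zero term, so $\sigma_{\rho_0}(\gamma)=\sigma(\gamma(0))$.
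\end{proof}

\begin{corollary}\label{line}
Let $\gamma\in\Br(F(s))$ be $p$-primary and unramified at $0$ and $\infty$, with $\gamma(0)-\gamma(\infty)=n\beta_0$. Assume that one of the following holds:
\begin{enumerate}
\item $\gamma$ is split by $F_i(s)$ for $i=1,2,3$;
\item $\gamma\cup(u_l)=0$ for $l=1,\dots,N$.
\end{enumerate}
Then $q$ divides $n$.
\end{corollary}

\begin{proof}
Proposition \ref{rigid} applies to the discs with coordinates $s$ and $1/s$. In case (2) this follows from Proposition \ref{key}. The two discs have the same field $H_1$, so $\sigma(\gamma(0))=\sigma(\gamma(\infty))$. Thus $n\sigma(\beta_0)=0$.
\end{proof}

\section{The generic fiber of the fundamental map}\label{secPhi}

In this section $d=rg$, and $X$ is as in Theorem \ref{A}. By Lemma \ref{models} we may work with the model $Y_{r,d}$.

\begin{proposition}\label{lowerPhi}
If the prime power $q$ divides $r$ and $d\ge3q$, then $q$ divides $\tau(X)$.
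\end{proposition}

\begin{proof}
Let $m=d/q$, so that $m\ge\max(3,g)$. Choose a surjection $j\mapsto i(j)$ from $\{1,\dots,m\}$ to $\{1,2,3\}$, and put $V=\prod_jR_{F_{i(j)}/F}\,C$. This is a form of $C^d$ over $F$, with a finite surjective map to $C^{(d)}$.

A general $L$ has the form $\cO_C(q\xi_1+\dots+q\xi_m)$ with general points $\xi_j\in C$, which we may assume to be defined over $k$. The tuple $(\xi_j)$ is an $F$-point of $V$. The map $V\to\pic^d(C)$ is smooth there, because $m\ge g$. Since $F$ is complete, the implicit function theorem shows that $F$-points are Zariski dense in $V$. They are also dense in a component of dimension $d-g$ of the fiber over $L$.

So, for $B=C^{(d)}$ and for $B=|L|$, the image of $V(F)$ contains a divisor $D\in B^0(F)$ with $Y_D\ne\emptyset$. The residue fields of $D$ are the $F_{i(j)}$. By Lemma \ref{points} there are $P_0,P_1\in Y_D(F)$ with $\beta(P_0)=0$ and $\beta(P_1)=\beta_0$.

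Let $\gamma$ be the $p$-primary part of the class given by Lemma \ref{torsion}. By Lemma \ref{points}, each $\beta(Q_j)$ vanishes over $E_j\otimes_FF_i$. Hence $\gamma$ is split by every $F_i(s)$, and Corollary \ref{line}(1) applies.
\end{proof}

\begin{proposition}\label{torus}
If $g=2$ and $r=p$ is an odd prime, then $X$ is not retract rational.
\end{proposition}

\begin{proof}
The generic divisor has Galois group $S_{2p}$. For $|L|$ this is the uniform position theorem \cite[Ch.~III]{ACGH}, since $L$ is very ample. We extend scalars to the fixed field of $\Gamma=\langle\gamma_1,\gamma_2\rangle$, where $\gamma_1,\gamma_2$ are disjoint $p$-cycles with supports $X_1,X_2$.

Express the points of $\PP^{p-1}$ indexed by $X_2$ in a basis given by the points indexed by $X_1$. The result is a $p\times p$ matrix, defined up to scaling its rows and columns. Thus $X$ becomes birational to the torus with character lattice
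$$\Lambda_0=\ker\bigl(\ZZ[X_1\times X_2]\to I,\ (x,y)\mapsto x-y\bigr),$$
where $I\subset\ZZ[X_1\sqcup X_2]$ is the lattice of elements of degree zero.

Put $P=\ZZ[X_1]\oplus\ZZ[X_2]\oplus\ZZ$ and $P'=\ZZ[X_1\times X_2]\oplus P$. Extend the surjection above to $P'\to I$ by
$$x\mapsto x-\gamma_1x,\qquad y\mapsto y-\gamma_2y,\qquad 1\mapsto\textstyle\sum x-\sum y,$$
and let $\Lambda$ be the kernel. Since $\Lambda/\Lambda_0\cong P$, the tori defined by $\Lambda$ and $\Lambda_0$ are stably birational.

The map $P'\to I$ is surjective on the invariants of each subgroup of $\Gamma$. Indeed, the invariants of $\gamma_2$ are generated by the elements $x-\gamma_1x$ and $px-\sum y$, and symmetrically for $\gamma_1$. The invariants of any other non-trivial subgroup are generated by $\sum x-\sum y$. Hence $H^1(\Gamma',\Lambda)=0$ for all subgroups $\Gamma'$.

Suppose that $X$ is retract rational. By Saltman's criterion \cite[Thm.~3.14]{Sa}, $\Lambda$ embeds in a permutation lattice with quotient a direct summand of a permutation lattice. This extension splits, by the vanishing of $H^1$. As $\Gamma$ is a $p$-group, the Krull--Schmidt theorem shows that $\Lambda\otimes\ZZ_p$ is a sum of modules $\ZZ_p[\Gamma/\Gamma']$. Its rank is $p^2+2$ and its invariants have rank $3$, so there are three summands. One of them is free, because $3p<p^2+2$.

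A saturated free submodule of a $\ZZ_p[\Gamma]$-lattice is a direct summand. Cancelling it from $P'\otimes\ZZ_p\cong\ZZ_p[\Gamma]\oplus(P\otimes\ZZ_p)$, we see that $I\otimes\ZZ_p$ is a quotient of $P\otimes\ZZ_p$. It is then generated by elements fixed by $\gamma_1$ or by $\gamma_2$. But the degree on $X_1$ of any such element is divisible by $p$, whereas that of $x-y$ is $1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{torsion}, $\tau(X)$ divides $r$. If $g\ge3$, Proposition \ref{lowerPhi} applies to every prime power dividing $r$, so $\tau(X)=r$.

Now let $g=2$. If $r$ is composite, Proposition \ref{lowerPhi} applies to each prime factor of $r$, so $\tau(X)>1$. If $r$ is an odd prime, we use Proposition \ref{torus}. If $r=2$, then $X$ is a curve of genus zero, which has a rational point by Lemma \ref{points}.
\end{proof}

\section{Application to the moduli spaces of vector bundles}\label{secU}

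The Mumford curves form a non-empty $p$-adic open subset of the moduli space of curves, so one of them has a moduli point which is generic over $\QQ$. Any two generic points are conjugate under $\operatorname{Aut}(\CC)$. Hence a curve with generic moduli point, and so a very general curve, is $p$-degenerate for all $p$.

The case $r=1$ is trivial, so let $r\ge2$. Tensoring by a line bundle, we may take $d$ as large as we wish. By Lemma \ref{models} we can then replace $\cU_C(r,d)$ by $Y=Y_{r,d}$. The fibers of $\det$ are unirational, so $\det$ is the Albanese map of any smooth projective model.

Assume now that $C$ is $p$-degenerate, that $q$ divides $h$, and that $g\ge N=3q+2$. Let $M$ be the largest power of $p$ dividing $r$, and let $\beta_p$ be the $p$-primary part of $\beta$. We enlarge $k$ so that $c_0$, $\mu_M$ and the points of $J[M]$ are rational, and so that $J$ has a rigid analytic uniformization
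$$\theta\colon\mathbb G_m^g\longrightarrow J$$
whose kernel is a lattice \cite[Ch.~6]{FvdP}.

\begin{lemma}\label{cup}
Let $E_0$ be a complete valued extension of $k$. Let $w\in(E_0^*)^g$ and $t\in\theta(w)+MJ(E_0)$. Then for every field $E\supset E_0$ and every $P\in Y_t(E)$ we have $\beta_p(P)\cup(w_l)=0$ for $l=1,\dots,g$.
\end{lemma}

\begin{proof}
Let $\delta\colon J(E)\to H^1(E,J[M])$ be the Kummer map. The point $t$ is the sum of the norms of the classes $\xi-c_0\in J(E(\xi))$, where $\xi$ runs over the closed points of $\Phi(P)$. So $\delta(t)$ is a sum of corestrictions from the fields $E(\xi)$. These fields split $\beta_p(P)$ by Lemma \ref{points}. The projection formula gives $\beta_p(P)\cup\delta(t)=0$ in $H^3(E,\mu_M\otimes J[M])$.

Now $\theta$ embeds $\mu_M^g$ in the constant module $J[M]$ as a direct summand. Under this embedding, $\delta(t)$ is the image of the Kummer class of $w$. Projecting to the factors gives the claim.
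\end{proof}

\begin{lemma}\label{exist}
Let $J^0\subset J$ be a dense open set. There is a point
$$t\in J^0(F)\cap\bigl(\theta(u_1,\dots,u_N,1,\dots,1)+MJ(F)\bigr),$$
and there are $P_0,P_1\in Y_t(F)$ with $\beta(P_0)=0$ and $\beta(P_1)=\beta_0$.
\end{lemma}

\begin{proof}
Write $d=q(d_1+d_2+d_3)$ with $d_i\ge g$. Choose an effective divisor $D_i$ over $F_i$ such that $D_i-d_ic_0$ has class $\theta(x_1-z_i,\dots,x_N-z_i,1,\dots,1)$. Then $(D_i)$ is an $F$-point of the smooth, geometrically irreducible variety $V=\prod_iR_{F_i/F}\,C^{(d_i)}$. The sum of the norms maps $V$ onto $C^{(d)}$, and the image of $(D_i)$ in $J$ is $\theta(u_1,\dots,u_N,1,\dots,1)$.

The subgroup $MJ(F)$ is open, and every neighbourhood of $(D_i)$ in $V(F)$ is Zariski dense. So after a small perturbation the divisor $D=\sum\Nm D_i$ has $Y_D\neq\emptyset$, and its class $t$ is as required. Each residue field of $D$ contains one of the $F_i$, and so splits $\beta_0$. Lemma \ref{points} now gives $P_0$ and $P_1$.
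\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{torsion}, $n=\tau(X)$ divides $h$, for any curve. For the second claim, take $J^0$ as in Lemma \ref{torsion}, and take $t,P_0,P_1$ as in Lemma \ref{exist}. Let $\gamma\in\Br(F(s))$ be the $p$-primary part of the class given by Lemma \ref{torsion}. Then $\gamma(0)-\gamma(\infty)=n\beta_0$. By Lemma \ref{cup} and the projection formula, $\gamma\cup(u_l)=0$ for $l=1,\dots,N$. Corollary \ref{line}(2) shows that $q$ divides $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
A stable birational equivalence induces an isomorphism of Albanese varieties. The Jacobian of a very general curve has N\'eron--Severi rank one, and so only one principal polarization. Thus $C\cong C'$ by Torelli's theorem. The generic fibers of the two determinant maps are then stably birational, up to an automorphism of $\CC(J)$. By Theorem \ref{C} their torsion orders are $h$ and $h'$, so $h=h'$. If the spaces are birational, then $r=r'$ by comparing dimensions. Both converse statements follow from \cite[Thm.~1.1]{KS}.
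\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We take $q=p$, so that $g\ge N+1$. Suppose that $Y\times\mathbb A^m$ is birational to $J\times Z$, where $Z$ is smooth and projective and absorbs any projective space factor. Comparing Albanese varieties shows that the Albanese variety of $Z$ is trivial. After composing with an automorphism of the variety $J$, the birational map is therefore a map over $J$.

Shrinking $Y$, we obtain a dense open set $W\subset J\times Z$ and a surjective morphism $W\to Y$ over $J$ whose fibers are open subsets of $\mathbb A^m$. We enlarge $k$ so that all of this is defined over $k$, and so that $p\mid e$.

Take $t$ and $P_1$ as in Lemma \ref{exist}, and lift $P_1$ to a point $(t,\zeta)\in W(F)$. We keep $\zeta$ fixed and move $t$ along the last coordinate of the torus:
$$t(s)=t+\theta(1,\dots,1,1+ps)\in J(R).$$
The point $(t(s),\zeta)$ lies in $W$ over a Zariski neighbourhood of $s=0$ in $\operatorname{Spec}R$. Pulling back $\beta_p$ gives a class $\gamma\in\Br(\Frac R)$, unramified at $0$, with $\gamma(0)=\beta_0$. By Lemma \ref{cup}, over every field $H_\rho$ we have
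\begin{equation}\label{last}
\gamma\cup(u_1)=\dots=\gamma\cup(u_N)=0,\qquad\gamma\cup(1+ps)=0.
\end{equation}

By Proposition \ref{key}, $\gamma$ is split by all the fields $K_\rho(z_i)$. In particular it is killed by $p$ over $K_1$, and we may view it in $K^M_2(K_1)/p$. By Proposition \ref{rigid} its specialization is $\{a,b\}$. Hence $\gamma\equiv\{a,b\}+\{w,\pi\}$ modulo $U^1$, for some unit $w$.

Let $\epsilon\in\overline\FF_p^*$ be the residue of $p/\pi^e$. The class of $\{1+ps\}\cdot\gamma$ in $U^e/U^{e+1}$ is
$$\rho_e\bigl(\epsilon\bar s\dlog a\wedge\dlog b,\ \epsilon\bar s\dlog w\bigr).$$
We have $0<e<e'$ and $p\mid e$, and the first of these forms is not closed. By (F3) the class is not zero. By (F2) this contradicts the last equality of \eqref{last}.

The statement about $G_\alpha(r,rg,r)$ follows, because this space is birational to $\cU_C(r,0)$ and $C^{(rg)}$ is birational to $J\times\PP^{(r-1)g}$.
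\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH}
E.~Arbarello, M.~Cornalba, P.~A.~Griffiths, and J.~Harris,
{\em Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem{Bl}
S.~Bloch,
{\em Algebraic cycles and higher $K$-theory},
Adv. Math. {\bf 61} (1986), 267--304.

\bibitem{BE}
S.~Bloch and H.~Esnault,
{\em The coniveau filtration and non-divisibility for algebraic cycles},
Math. Ann. {\bf 304} (1996), 303--314.

\bibitem{BK}
S.~Bloch and K.~Kato,
{\em $p$-adic \'etale cohomology},
Publ. Math. IH\'ES {\bf 63} (1986), 107--152.

\bibitem{BB}
M.~Bolognesi and S.~Brivio,
{\em Coherent systems and modular subvarieties of $\SU_C(r)$},
arXiv:1109.5467.

\bibitem{BGMN}
S.~B.~Bradlow, O.~Garc\'ia-Prada, V.~Mu\~noz, and P.~E.~Newstead,
{\em Coherent systems and Brill--Noether theory},
Internat. J. Math. {\bf 14} (2003), 683--733.

\bibitem{CL}
A.~Chatzistamatiou and M.~Levine,
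{\em Torsion orders of complete intersections},
Algebra Number Theory {\bf 11} (2017), 1779--1835.

\bibitem{CTP}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka,
{\em Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016), 371--397.

\bibitem{En}
S.~Endo,
{\em On the rationality of algebraic tori of norm type},
J. Algebra {\bf 235} (2001), 27--35.

\bibitem{FR}
M.~Florence and Z.~Reichstein,
{\em The rationality problem for forms of $\overline M_{0,n}$},
arXiv:1709.05698.

\bibitem{FvdP}
J.~Fresnel and M.~van der Put,
{\em Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem{Fu}
W.~Fulton,
{\em Rational equivalence on singular varieties},
Publ. Math. IH\'ES {\bf 45} (1975), 147--167.

\bibitem{GS}
P.~Gille and T.~Szamuely,
{\em Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

\bibitem{HKO}
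S.~Hasegawa, K.~Kanai, and Y.~Oki,
{\em The rationality problem for multinorm one tori},
arXiv:2504.04078.

\bibitem{Hoc}
G.~Hochschild,
{\em Simple algebras with purely inseparable splitting fields of exponent 1},
Trans. Amer. Math. Soc. {\bf 79} (1955), 477--489.

\bibitem{Hof}
N.~Hoffmann,
{\em Rationality and Poincar\'e families for vector bundles with extra structure on a curve},
Int. Math. Res. Not. (2007), Art. ID rnm010.

\bibitem{Iy}
J.~N.~N.~Iyer,
{\em Rationality of quiver moduli spaces, their Galois descents and Hurwitz spaces},
arXiv:2612.50676.

\bibitem{KS}
A.~King and A.~Schofield,
{\em Rationality of moduli of vector bundles on curves},
Indag. Math. (N.S.) {\bf 10} (1999), 519--535.

\bibitem{Ko}
J.~Koll\'ar,
{\em Nonrational hypersurfaces},
J. Amer. Math. Soc. {\bf 8} (1995), 241--249.

\bibitem{Na}
J.~Nakamura,
{\em Cohomological symbol for henselian discrete valuation fields},
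in: Invitation to higher local fields, Geom. Topol. Monogr. {\bf 3} (2000), 43--51.

\bibitem{Sa}
D.~J.~Saltman,
{\em Retract rational fields and cyclic Galois extensions},
Israel J. Math. {\bf 47} (1984), 165--215.

\bibitem{To}
B.~Totaro,
{\em Hypersurfaces that are not stably rational},
J. Amer. Math. Soc. {\bf 29} (2016), 883--891.

\end{thebibliography}

\end{document}
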